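\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{prop}[satz]{Proposition}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{defn}[satz]{Definition}
\newtheorem{bem}[satz]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Xan}{X^{\an}}
\newcommand{\Ktilde}{\widetilde{K}}
\newcommand{\XS}{\mathcal{X}}
\newcommand{\YS}{\mathcal{Y}}
\newcommand{\WS}{\mathcal{W}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\At}{At}
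\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\chr}{char}

\title[Homology of non-archimedean varieties]{The homology of smooth non-archimedean varieties is generated by tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the tropical Dolbeault cohomology in bidegree $(0,q)$, that is, the singular cohomology of the Berkovich space, for smooth proper varieties of any dimension.
In residue characteristic zero we prove that the rational homology of the Berkovich space is spanned by continuous images of real tori.
The same holds for projective varieties when the residue characteristic is large in terms of the Hilbert polynomial and the embedding dimension.
The main idea is to transport the vanishing tori of a degeneration by the global monodromy of an algebraic family.
As applications in residue characteristic zero, we determine which closed manifolds are dominated by such Berkovich spaces, and we show that the second rational homology of their fundamental groups is generated by commuting pairs.
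\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth proper variety over an algebraically closed, complete and non-trivially valued non-archimedean field $K$, with residue field $\Ktilde$.
The real differential forms of A.~Chambert-Loir and A.~Ducros \cite{CLD} give rise to tropical Dolbeault cohomology groups $\HH^{p,q}(\Xan)$ of the Berkovich space $\Xan$, whose dimensions $h^{p,q}(\Xan)$ are the tropical Hodge numbers.
By a theorem of P.~Jell \cite[Corollary 4.6]{Jell16} we have
\begin{align*}
\HH^{0,q}(\Xan) \cong \HH^q_{\mathrm{sing}}(\Xan,\R).
\end{align*}
For a curve, $\Xan$ has the homotopy type of a finite graph. Every finite connected graph occurs, and when Poincar\'e duality holds the graph determines all tropical Hodge numbers \cite{Jell19}.

In higher dimension $\Xan$ is described by the dual complex of a degeneration, and it is a basic problem to understand which spaces arise in this way.
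We solve the homological version of this problem, which asks for the homology classes that can be carried by such spaces.
Write $\T^q := (\R/\Z)^q$. This torus is itself homotopy equivalent to the analytification of a product of Tate curves. Our main result says that tori account for all classes.

\begin{theointro}[Theorem \ref{thm families}, Corollary \ref{kor main}] \label{ThmA}
Let $X$ be a smooth proper variety over $K$. Assume one of the following.
\begin{enumerate}
\item The residue field $\Ktilde$ has characteristic zero.
\item The variety $X$ is a closed subvariety of $\PP^n_K$ with Hilbert polynomial $P$, and $\chr \Ktilde$ exceeds a constant $p_0(n,P)$.
\end{enumerate}
Then for all $q$ the vector space $\HH_q(\Xan,\Q)$ is spanned by the classes $g_*[\T^q]$, where $g \colon \T^q \to \Xan$ runs through the continuous maps.
\end{theointro}

We add a few comments.
\begin{itemize}
\item
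In terms of forms, a $d''$-closed $(0,q)$-form on $\Xan$ is $d''$-exact if and only if its class pairs to zero with every torus.
\item
Nothing is assumed about the reduction of $X$ or about the value group of $K$. Case (2) includes the fields $\C_p$.
\item
The conclusion holds for the dual complex of every proper strictly semistable model over $\C[[t]]$ (see Corollary \ref{kor dual complex}).
\item
The statement is false with integer coefficients (see Remark \ref{bem integral}).
\end{itemize}

We say that a space $Z$ \emph{dominates} a closed connected oriented $q$-manifold $M$ if some continuous map $Z \to M$ is non-zero on $\HH_q(\,\cdot\,,\Q)$.

\begin{theointro}[Theorem \ref{thm domination}] \label{ThmB}
Let $\chr \Ktilde = 0$. A closed connected oriented $q$-manifold $M$ is dominated by the analytification of a smooth proper $K$-variety if and only if there is a map $\T^q \to M$ of non-zero degree.
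\end{theointro}

Theorem \ref{ThmA} also produces abelian subgroups of the topological fundamental group.

\begin{theointro}[Theorem \ref{thm groups}] \label{ThmC}
Let $\chr \Ktilde = 0$, let $X$ be a smooth proper variety over $K$ and put $\Gamma := \pi_1(\Xan)$.
For every subgroup $\Gamma' \subset \Gamma$ of finite index, $\HH_2(\Gamma',\Q)$ is spanned by the classes of subgroups isomorphic to $\Z^2$.
If $\Xan$ is aspherical and $h^{0,q}(\Xan) \neq 0$, then $\Gamma$ contains $\Z^q$.
\end{theointro}

\subsection{Relation with earlier work}

V.~Berkovich showed that a variety with a polystable model retracts onto a skeleton which is determined by the special fiber \cite{Ber99}. He also identified the cohomology of the non-archimedean space attached to a complex degeneration with the weight zero part of the limit mixed Hodge structure \cite{Ber09}. We refer to S.~Payne's survey \cite{Payne} for this circle of ideas.
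More is known for special classes of varieties. M.~Brown and T.~Foster proved contractibility for rationally connected varieties over $\C((t))$ \cite{BF}, and there is a large literature on varieties with trivial canonical bundle, see for example \cite{NX, KX, BM}.

J.~Koll\'ar showed that every finite simplicial complex is the dual complex of a projective simple normal crossing variety \cite{Kollar}. Restrictions must therefore come from the existence of a smoothing.
The closest predecessor of our results is due to D.~Cartwright \cite{CartExcl}: the dual complex of a degeneration of algebraic surfaces is not homeomorphic to a closed surface of negative Euler characteristic.
His proof uses his theory of tropical complexes \cite{CartSurf}, which encodes the Hodge index theorem on the components of the special fiber.
In residue characteristic zero, Theorem \ref{ThmB} extends this obstruction to varieties and manifolds of all dimensions and from homeomorphisms to continuous maps, and it is an equivalence.
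Theorem \ref{ThmA} does not follow from the axioms of a tropical complex (see Proposition \ref{prop example}).
The analogous domination problem for compact K\"ahler manifolds was studied by J.~Carlson and D.~Toledo \cite{CT}.

Y.~Liu constructed monodromy maps $\HH^{q,0}(\Xan) \to \HH^{0,q}(\Xan)$. He conjectured that they are bijective when $\Ktilde$ is algebraic over a finite field \cite[Conjecture 5.2]{Liu}, and Jell proved this for curves \cite{Jell19}.
We use the counterpart of this bijection for limit mixed Hodge structures, which is a classical theorem. We do not prove new cases of Liu's conjecture, and our results concern the bidegrees $(0,q)$ only. We also leave Theorem \ref{ThmA} open in small residue characteristic (see Remark \ref{bem small p}).

\subsection{Techniques and plan of the paper}

Consider first a semistable degeneration over a complex algebraic curve, with smooth fiber $F$ and dual complex $\Delta$.
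There is a natural map $\pi \colon F \to \Delta$, and every simplex of $\Delta$ gives a vanishing torus in $F$, as in the work of C.~H.~Clemens \cite{Clemens}.
These tori are contracted by $\pi$, so they do not contribute to the homology of $\Delta$.
The new step is to move them along loops in the whole base curve before applying $\pi$.

We carry this out in dual form in Section \ref{sect complex}. Let $N$ be the logarithm of the local monodromy.
The classes in $\HH^q(F)$ that vanish on all tori are killed by $N^q$. They form a subrepresentation of the global monodromy, which is a direct summand by P.~Deligne's semisimplicity theorem. Hence none of them, except zero, lies in the image of $N^q$. This image is $\pi^*\HH^q(\Delta)$.

In Section \ref{sect main} we pass to non-archimedean fields. We apply the semistable reduction theorem of K.~Adiprasito, G.~Liu and M.~Temkin \cite{ALT} to a family containing $X$. Since the skeleton depends only on the special fiber, we may then replace the valuation ring of $K$ by a curve through the same point of the base. The section ends with the applications.

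\section{Preliminaries}

From now on $K$ denotes a field as in the introduction, and $K^\circ$ is its valuation ring.
A variety is an integral separated scheme of finite type over a field.
Homology and cohomology are singular and have rational coefficients unless we say otherwise.

\subsection{Toral classes}

\begin{defn}
Let $Z$ be a topological space. A class in $\HH_q(Z)$ is \emph{toral} if it is a $\Q$-linear combination of classes $g_*[\T^q]$ for continuous maps $g \colon \T^q \to Z$.
We say that $Z$ has \emph{toral homology} if all its homology classes are toral.
The space of \emph{atoral} cohomology classes is
\begin{align*}
\At^q(Z) := \{ \alpha \in \HH^q(Z) \mid g^*\alpha = 0 \text{ for all } g \colon \T^q \to Z \}.
\end{align*}
\end{defn}

\begin{lem} \label{lem toral}
Let $f \colon Z \to Z'$ be a continuous map.
\begin{enumerate}
\item The space $Z$ has toral homology if and only if $\At^q(Z) = 0$ for all $q \geq 1$.
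\item We have $f^*\At^q(Z') \subset \At^q(Z)$.
\item If $Z$ has toral homology and $f$ is surjective on homology, then $Z'$ has toral homology.
\item If $Z$ is homotopy equivalent to a torus of any dimension, then $f^*\At^q(Z') = 0$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $\At^q(Z)$ is the annihilator of the toral classes, and $\HH_0(Z)$ is spanned by points. This gives (1). Composition with $f$ gives (2) and (3). The homology of a torus is spanned by its coordinate subtori, so (4) follows from (1) and (2).
\end{proof}

\subsection{Polystable models and skeleta}

\begin{defn} \label{defn polystable}
Let $B$ be a scheme and $B^\circ \subset B$ an open subscheme.
A morphism $\YS \to B$ of finite presentation is \emph{polystable relative to $B^\circ$} if, \'etale locally on $B$ and on $\YS$, there is an \'etale $B$-morphism from $\YS$ to a finite fiber product over $B$ of schemes of the form
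\begin{align*}
\{ z_0 \cdots z_r = a \} \subset \mathbb{A}^{d+1}_B, \qquad r \leq d,
\end{align*}
where each $a$ is a function on $B$ that is invertible on $B^\circ$.
If $B$ is the spectrum of a valuation ring of rank one, we always take $B^\circ$ to be the generic point.
\end{defn}

Such a morphism is flat with geometrically reduced fibers, and it is smooth over $B^\circ$. The property is stable under base change and under shrinking $B^\circ$.

To a polystable scheme $Y$ over a field, Berkovich attaches a polysimplicial set \cite[Section 3]{Ber99}. We denote its geometric realization by $\Delta(Y)$. If $Y$ has simple normal crossings, then $\Delta(Y)$ is the usual dual complex.

\begin{satz}[{\cite[Sections 5 and 8]{Ber99}}] \label{thm Berkovich}
Let $L$ be a complete, non-trivially valued non-archimedean field with algebraically closed residue field. Let $\YS$ be a proper polystable scheme over $L^\circ$ with special fiber $Y$. Then $\YS_L^{\an}$ is homotopy equivalent to $\Delta(Y)$.
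\end{satz}

We will use repeatedly that $\Delta(Y)$ does not depend on $L$ or on $\YS$.

The next statement is a consequence of the main theorem of \cite{ALT}, which was conjectured by D.~Abramovich and K.~Karu \cite{AK}. The morphisms called semistable in these papers are those as in Definition \ref{defn polystable} for which $B$ is regular and the functions $a$ are part of a system of local coordinates.

\begin{satz}[\cite{ALT}] \label{thm ALT}
Let $\XS \to S$ be a surjective morphism of projective varieties over $\Q$ with geometrically integral generic fiber.
Then there are a projective alteration $B \to S$, a dense open subset $B^\circ \subset B$ and a projective birational morphism from a variety $\YS$ to the main component of $\XS \times_S B$, such that $\YS \to B$ is polystable relative to $B^\circ$.
\end{satz}

This theorem changes the generic fiber birationally. The following lemma compensates for that. Over $\C((t))$ stronger statements are known, see \cite{BF}.

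\begin{lem} \label{lem blowup}
Let $X$ be a smooth proper variety over $K$ and let $X' \to X$ be a composition of blow-ups along smooth centers. Then $\HH_q({X'}^{\an}) \to \HH_q(\Xan)$ is bijective for all $q$.
\end{lem}

\begin{proof}
It suffices to treat one blow-up. The map ${X'}^{\an} \to \Xan$ is a surjection of compact Hausdorff spaces. Its fiber over a point $x$ is the analytification of a projective space over $\mathscr{H}(x)$, which is contractible \cite[Theorem 6.1.5]{Ber90}. By the Vietoris--Begle theorem the map induces an isomorphism on the cohomology of the constant sheaf $\Q$. Both spaces are locally contractible \cite[Section 9]{Ber99}, so this is singular cohomology. The claim follows by duality.
\end{proof}

\section{Vanishing tori and global monodromy} \label{sect complex}

\begin{defn}
Let $k$ be an algebraically closed field. A \emph{semistable degeneration} over $k$ consists of a smooth algebraic curve $C$ over $k$, a point $0 \in C(k)$ and a flat projective morphism $f \colon \WS \to C$ from a smooth variety, such that $f$ is smooth over $C^* := C \setminus \{0\}$ and $Y := f^{-1}(0)$ is a reduced divisor with simple normal crossings. Its \emph{dual complex} is $\Delta(Y)$.
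\end{defn}

In this section we fix a semistable degeneration over $\C$ of relative dimension $d$, and we use the complex topology.
We write $\Delta := \Delta(Y)$. We choose a small disc $D \subset C$ around $0$ and a point $t \in D^* := D \setminus \{0\}$, and we put $F := f^{-1}(t)$.
The monodromy $T$ of $D^*$ acts unipotently on $\HH^q(F)$, and we put $N := \log T$.

\subsection{The dual complex and the image of $N^q$}

The space $\HH^q(F)$ carries the limit mixed Hodge structure of Schmid and Steenbrink \cite{Schmid, Steenbrink}. We need the following classical facts, for which we also refer to \cite{Morrison} and \cite[Chapter 11]{PS}.

\begin{enumerate}
\item[(H1)] The weights of $\HH^q(F)$ lie in $[0,2q]$. The operator $N$ lowers the weight filtration $W$ by $2$, and $N^j \colon \mathrm{Gr}^W_{q+j} \to \mathrm{Gr}^W_{q-j}$ is bijective for all $j \geq 0$.
\item[(H2)] The Clemens--Schmid sequence
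\begin{align*}
\HH_{2d+2-q}(Y)(-d-1) \to \HH^q(Y) \overset{c^*}{\to} \HH^q(F) \overset{N}{\to} \HH^q(F)(-1)
\end{align*}
is an exact sequence of mixed Hodge structures. Here $c \colon F \to Y$ is the inclusion of $F$ into $f^{-1}(D)$, followed by a deformation retraction onto $Y$.
\end{enumerate}

The next proposition is well known. We include the proof because we need the identification to be induced by a continuous map.

\begin{prop} \label{prop weight zero}
There is a continuous map $\pi \colon F \to \Delta$ such that, for all $q \geq 1$, the map $\pi^* \colon \HH^q(\Delta) \to \HH^q(F)$ is injective with image $\im N^q$.
\end{prop}

\begin{proof}
Let $Y_a$ be the disjoint union of the $(a+1)$-fold intersections of components of $Y$. These spaces form a semisimplicial space $Y_\bullet$, and the projection $|Y_\bullet| \to Y$ is a homotopy equivalence. Collapsing every connected component of every $Y_a$ to a point gives a map $|Y_\bullet| \to \Delta$. We thus obtain a map $\kappa \colon Y \to \Delta$, well defined up to homotopy.

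The spectral sequence $E_1^{a,b} = \HH^b(Y_a) \Rightarrow \HH^{a+b}(Y)$ degenerates at $E_2$ and defines the weight filtration of $\HH^*(Y)$. The map $\kappa$ identifies its row $b = 0$ with the cellular cochain complex of $\Delta$. Hence $\kappa^*$ is an isomorphism from $\HH^q(\Delta)$ onto $W_0\HH^q(Y)$.

The weights of $\HH^m(Y)$ are at most $m$, so the first term in (H2) has weights at least $q \geq 1$. The last term has weights at least $2$. Therefore $c^*$ maps $W_0\HH^q(Y)$ isomorphically onto $W_0\HH^q(F)$. By (H1) we have $W_0\HH^q(F) = \im N^q$. We may take $\pi := \kappa \circ c$.
\end{proof}

\subsection{Atoral classes and the kernel of $N^q$}

\begin{prop} \label{prop kernel}
For all $q \geq 1$ we have $N^q \At^q(F) = 0$.
\end{prop}

\begin{proof}
Let $\widetilde{D}^* \to D^*$ be the universal covering, let $\WS_\infty := \WS \times_C \widetilde{D}^*$, and denote the projection by $j \colon \WS_\infty \to f^{-1}(D)$.
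The inclusion of $F$ as a fiber of $\WS_\infty \to \widetilde{D}^*$ is a homotopy equivalence. It identifies $\At^q(F)$ with $\At^q(\WS_\infty)$, and $T$ with the action of a generator of the deck group.
Let $\psi^b := (R^b j_* \Q)|_Y$ be the sheaves of nearby cycles. Since $f$ is proper, there is a $T$-equivariant spectral sequence
\begin{align} \label{eq nearby}
E_2^{a,b} = \HH^a(Y,\psi^b) \Rightarrow \HH^{a+b}(\WS_\infty).
\end{align}
We denote the associated filtration by $\HH^q(\WS_\infty) = L^0 \supset L^1 \supset \dots \supset L^{q+1} = 0$.

We compute the stalks of $\psi^b$. Near $y \in Y$ there are holomorphic coordinates in which $f = z_0 \cdots z_r$. Let $U$ be a polydisc of small radius $\varepsilon$ in these coordinates. Writing $z_i = e^{w_i}$ for $i \leq r$, we identify $j^{-1}(U)$ with the product of a polydisc and
\begin{align*}
\{ w \in \C^{r+1} \mid \operatorname{Re} w_i < \log \varepsilon \text{ for all } i \} \big/ \{ \lambda \in (2\pi\sqrt{-1}\,\Z)^{r+1} \mid \textstyle\sum_i \lambda_i = 0 \}.
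\end{align*}
Thus $j^{-1}(U)$ is homotopy equivalent to $\T^r$. The deck transformation translates $w_0$ by $2\pi\sqrt{-1}$, and so it is homotopic to the identity of $j^{-1}(U)$.

This has two consequences.
First, $T$ acts trivially on all sheaves $\psi^b$, hence on the $E_2$-page of (\ref{eq nearby}). This gives $(T-1)L^a \subset L^{a+1}$ for all $a$.
Second, a class $\beta \in \At^q(\WS_\infty)$ restricts to zero on each $j^{-1}(U)$ by Lemma \ref{lem toral} (4). So $\beta$ lies in the kernel of the edge map $\HH^q(\WS_\infty) \to \HH^0(Y,\psi^q)$, which is $L^1$.

We conclude that $(T-1)^q\beta \in L^{q+1} = 0$. Since $N$ is the product of $T-1$ with a polynomial in $T$, we obtain $N^q\beta = 0$.
\end{proof}

\subsection{Homology of the dual complex}

So far we have only used the family over $D$. We now use the whole curve $C$.

\begin{satz} \label{thm complex}
The dual complex of a semistable degeneration over $\C$ has toral homology.
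\end{satz}

\begin{proof}
Let $q \geq 1$. The map $f$ is a topological fiber bundle over $C^*$, so every element of $\pi_1(C^*,t)$ acts on $\HH^q(F)$ through a homeomorphism of $F$. By Lemma \ref{lem toral} (2), the subspace $\At^q(F)$ is a subrepresentation.

By \cite[Th\'eor\`eme 4.2.6]{Deligne}, the monodromy representation on the rational cohomology of a smooth projective family over a smooth complex algebraic variety is semisimple. Hence there is a decomposition
\begin{align*}
\HH^q(F) = \At^q(F) \oplus V
\end{align*}
of representations of $\pi_1(C^*,t)$. Both summands are stable under $T$, and thus under $N$. Proposition \ref{prop kernel} now gives $\im N^q = N^q V \subset V$. In particular
\begin{align} \label{eq intersection}
\At^q(F) \cap \im N^q = 0.
\end{align}

Let $\alpha \in \At^q(\Delta)$. Then $\pi^*\alpha$ lies in $\At^q(F)$ by Lemma \ref{lem toral} (2), and in $\im N^q$ by Proposition \ref{prop weight zero}. So $\pi^*\alpha = 0$ by (\ref{eq intersection}). As $\pi^*$ is injective, we get $\alpha = 0$. The theorem follows from Lemma \ref{lem toral} (1).
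\end{proof}

\begin{bem}
The proof shows which tori suffice. We may replace $\At^q(F)$ by the annihilator of all $\pi_1(C^*,t)$-translates of the $q$-dimensional subtori of the vanishing tori $\T^r \simeq j^{-1}(U)$. The images of these translates under $\pi$ then span $\HH_q(\Delta)$.
\end{bem}

\section{Toral homology of Berkovich spaces} \label{sect main}

\subsection{From complex degenerations to polystable families}

In this subsection and the next, we spread out schemes and morphisms of finite presentation, together with their properties, as in \cite[\S\S 8, 9 and 17]{EGA}.

\begin{prop} \label{prop transfer}
Let $B$ be an integral scheme that is flat and of finite type over $\Z$, and let $B^\circ \subset B$ be a dense open subscheme. Let $\YS \to B$ be a projective morphism with geometrically connected fibers that is polystable relative to $B^\circ$.
Then there is an integer $m \geq 1$ such that for every geometric point $s$ of $B[1/m]$, the space $\Delta(\YS_s)$ is homotopy equivalent to the dual complex of a semistable degeneration over $\C$. In particular $\Delta(\YS_s)$ has toral homology.
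\end{prop}

\begin{proof}
By noetherian induction it suffices to show the following. Every integral closed subscheme $Z \subset B$ has a dense open subset whose geometric points satisfy the claim for some $m$.
If the function field of $Z$ has characteristic $p > 0$, we take $m = p$ and there is nothing to prove.
Otherwise let $k$ be an algebraic closure of this function field. The generic point of $Z$ defines a point $s_0 \in B(k)$.

\emph{Step 1: a curve through $s_0$.}
Every irreducible component of $B_k$ meets $B_k^\circ$, because $B_k \to B$ is flat. Any two closed points of an irreducible $k$-variety of positive dimension lie on an irreducible curve.
So there are a smooth curve $C$ over $k$, a point $0 \in C(k)$ and a morphism $g \colon C \to B_k$ with $g(0) = s_0$ and $g(C^*) \subset B_k^\circ$. If $s_0$ lies in $B^\circ$, we may take $g$ constant.

The family $g^*\YS$ is projective over $C$ and smooth over $C^*$. We apply the semistable reduction theorem in characteristic zero \cite{KKMS}. After replacing $C$ by an open subset of a finite covering, there is a semistable degeneration $\WS \to C$ that is isomorphic to $g^*\YS$ over $C^*$. Let $\Delta$ be its dual complex. The field $k$ embeds into $\C$, so $\Delta$ is also the dual complex of a semistable degeneration over $\C$.

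\emph{Step 2: spreading out.}
After shrinking $C$, we may assume that $0$ is the divisor of a function $u$.
There is a finitely generated subring $A \subset k$, such that $s_0$ comes from a dominant morphism $\Spec A \to Z$, and over which the data of Step 1 have models of the following kind.
\begin{enumerate}
\item A smooth curve $C_A \to \Spec A$ with a section $0$ that is cut out by $u$.
\item A morphism $g_A \colon C_A \to B$ that restricts to $\Spec A \to Z$ on this section and maps its complement $C_A^*$ to $B^\circ$.
\item A projective morphism $\WS_A \to C_A$ that is isomorphic to $g_A^*\YS$ over $C_A^*$, and that is Zariski locally \'etale over $C_A$-schemes of the form $\{z_0 \cdots z_r = u\}$.
\end{enumerate}
After enlarging $A$, we may further assume that the components of the special fiber of $\WS$, and the connected components of their intersections, extend to smooth $A$-schemes with geometrically connected fibers and the same incidence relations. Then every geometric fiber of $\WS_A$ along the section $0$ has dual complex $\Delta$.

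\emph{Step 3: comparison of two models.}
The image of $\Spec A \to Z$ contains a dense open subset. Let $s$ be a point of this subset with values in an algebraically closed field $k'$, of any characteristic. It lifts to a homomorphism $A \to k'$.
The completed local ring of $C_A \otimes_A k'$ at $0$ is $k'[[u]]$.
Over this ring, $g_A^*\YS$ and $\WS_A$ give two proper polystable models of the same smooth variety $X_s$ over $k'((u))$. The first has special fiber $\YS_s$, and the special fiber of the second has dual complex $\Delta$. Applying Theorem \ref{thm Berkovich} to both, we obtain homotopy equivalences
\begin{align*}
\Delta(\YS_s) \simeq X_s^{\an} \simeq \Delta.
\end{align*}
This proves the first claim. The second follows from Theorem \ref{thm complex}.
\end{proof}

\subsection{Smooth proper varieties}

\begin{satz} \label{thm families}
Let $S$ be a scheme of finite type over $\Z$ and let $\XS \to S$ be a smooth projective morphism with geometrically connected fibers.
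Then there is an integer $m \geq 1$ with the following property. For every field $K$ such that $m$ is invertible in $\Ktilde$, and for every $x \in S(K)$, the space $\XS_x^{\an}$ has toral homology.
\end{satz}

The point $x$ is not required to extend to $K^\circ$, so $\XS_x$ may have arbitrarily bad reduction.

\begin{proof}
By noetherian induction we may assume that $S$ is integral and affine, and it suffices to prove the claim over a dense open subset of $S$. As before, we may assume that the function field of $S$ has characteristic zero.

We compactify $\XS_\Q \to S_\Q$ to a morphism of projective varieties and apply Theorem \ref{thm ALT}. Spreading out the result, we find an integer $m \geq 1$ and the following data.
\begin{enumerate}
\item An integral scheme $B$, flat and projective over $\Z[1/m]$, a dense open subscheme $B^\circ \subset B$ and a dominant morphism $h \colon B^\circ \to S$.
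\item A projective morphism $\YS \to B$ that is polystable relative to $B^\circ$.
\item A $B^\circ$-morphism $\YS|_{B^\circ} \to h^*\XS$ that is birational on the generic fibers.
\end{enumerate}
The morphism $\YS \to B$ is flat and proper with geometrically reduced fibers, and its generic fiber is geometrically connected. So all its fibers are geometrically connected. We replace $m$ by a multiple for which Proposition \ref{prop transfer} holds for $\YS \to B$.

We apply Hironaka's elimination of indeterminacy \cite{Hironaka} to the inverse of the birational morphism in (3), over the function field of $B$. After shrinking $B^\circ$, we obtain $B^\circ$-morphisms
\begin{align} \label{eq sandwich}
\XS' \to \YS|_{B^\circ} \to h^*\XS
\end{align}
whose composition is a sequence of blow-ups along centers that are smooth over $B^\circ$. These blow-ups commute with base change.

The image of $h$ contains a dense open subset $U \subset S$. Suppose that $m$ is invertible in $\Ktilde$, and let $x \in U(K)$. Since $K$ is algebraically closed, $x$ lifts to a point $b \in B^\circ(K)$. Since $B$ is proper over $\Z[1/m]$, the point $b$ extends to a morphism $\Spec K^\circ \to B$. Let $s \in B(\Ktilde)$ be its reduction.

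The pullback of $\YS$ to $K^\circ$ is a proper polystable model of $\YS_b$ with special fiber $\YS_s$. Hence $\YS_b^{\an}$ has toral homology by Theorem \ref{thm Berkovich} and Proposition \ref{prop transfer}.
By Lemma \ref{lem blowup}, the composition
\begin{align*}
\HH_q\big((\XS'_b)^{\an}\big) \to \HH_q(\YS_b^{\an}) \to \HH_q(\XS_x^{\an})
\end{align*}
induced by (\ref{eq sandwich}) is bijective. So the second map is surjective, and we conclude by Lemma \ref{lem toral} (3).
\end{proof}

\begin{kor} \label{kor main}
For every $n$ and every polynomial $P$ there is a constant $p_0(n,P)$ such that $\Xan$ has toral homology in both of the following cases.
\begin{enumerate}
\item The variety $X$ is smooth and proper, and $\chr \Ktilde = 0$.
\item The variety $X$ is a smooth closed subvariety of $\PP^n_K$ with Hilbert polynomial $P$, and $\chr \Ktilde > p_0(n,P)$.
\end{enumerate}
\end{kor}

\begin{proof}
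The smooth geometrically connected subschemes of $\PP^n$ with Hilbert polynomial $P$ are parametrized by an open subscheme of the Hilbert scheme, which is of finite type over $\Z$. We apply Theorem \ref{thm families} to the universal family and put $p_0(n,P) := m$. This proves (2), and also (1) for projective $X$.

If $X$ is only proper and $\chr \Ktilde = 0$, then by Chow's lemma and \cite{Hironaka} there is a sequence of blow-ups $X' \to X$ along smooth centers with $X'$ projective. Now (1) follows from Lemma \ref{lem blowup}.
\end{proof}

\begin{kor} \label{kor dual complex}
Let $Y$ be the special fiber of a proper strictly semistable scheme over $\C[[t]]$ with geometrically connected generic fiber. Then the dual complex $\Delta(Y)$ has toral homology.
\end{kor}

\begin{proof}
Let $K$ be the completion of an algebraic closure of $\C((t))$. The base change of the scheme to $K^\circ$ is polystable with special fiber $Y$. We apply Theorem \ref{thm Berkovich} and Corollary \ref{kor main}.
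\end{proof}

\begin{bem} \label{bem integral}
Rational coefficients are necessary. By \cite{BM} and \cite{NX}, the homotopy type of $\PP^2(\C)$ occurs for the Hilbert square of a maximally degenerate K3 surface. The intersection form of $\T^4$ is even, so every map $\T^4 \to \PP^2(\C)$ has even degree.
\end{bem}

\begin{bem} \label{bem small p}
We do not know whether the assumption on $\Ktilde$ can be dropped. This would need a different source of tori. The surfaces uniformized by the $p$-adic Drinfeld plane are ball quotients when viewed over $\C$ (cf.~\cite{Mumford}). The associated complex surfaces therefore have no non-zero toral classes in degree $2$, whereas their Berkovich spaces can have non-zero $\HH_2$.
\end{bem}

\subsection{Domination and fundamental groups}

\begin{satz} \label{thm domination}
Let $\chr \Ktilde = 0$ and let $M$ be a closed connected oriented manifold of dimension $q$. The following are equivalent.
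\begin{enumerate}
\item There is a smooth proper variety $X$ over $K$ such that $\Xan$ dominates $M$.
\item There is a map $\T^q \to M$ of non-zero degree.
\end{enumerate}
If they hold, then $\pi_1(M)$ is virtually abelian of rank at most $q$, and $\HH^*(M)$ embeds into the exterior algebra $\bigwedge^* \Q^q$.
\end{satz}

\begin{proof}
Suppose that $f \colon \Xan \to M$ is non-zero on $\HH_q$. By Corollary \ref{kor main} there is a map $g \colon \T^q \to \Xan$ with $f_*g_*[\T^q] \neq 0$. So $f \circ g$ has non-zero degree.
Conversely, if $E$ is a Tate curve over $K$, then $(E^q)^{\an}$ is homotopy equivalent to $\T^q$ \cite[Section 6.5]{Ber90}.

For the last statement, recall that a map of non-zero degree between closed oriented manifolds is injective on rational cohomology, and that its image on fundamental groups has finite index.
\end{proof}

\begin{kor}
For $X$ as in Corollary \ref{kor main} and $q \geq 1$, Gromov's $\ell^1$-seminorm vanishes on $\HH_q(\Xan,\R)$. Equivalently, no non-zero class in $\HH^{0,q}(\Xan)$ is represented by a bounded singular cocycle.
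\end{kor}

\begin{proof}
Continuous maps do not increase the seminorm. It vanishes on $[\T^q]$, since $\T^q$ has a self-map of degree $2$. The second formulation is the dual one \cite{Gromov}.
\end{proof}

\begin{lem} \label{lem groups}
Let $G$ be a group. Every toral class in $\HH_q(BG)$ is a linear combination of fundamental classes of subgroups isomorphic to $\Z^q$.
\end{lem}

\begin{proof}
A map $\T^q \to BG$ is induced, up to homotopy, by a homomorphism $\Z^q \to G$. If this is not injective, then its image is a finitely generated abelian group of rank less than $q$. Such a group has no rational homology in degree $q$.
\end{proof}

\begin{satz} \label{thm groups}
Let $\chr \Ktilde = 0$, let $X$ be a smooth proper variety over $K$ and put $\Gamma := \pi_1(\Xan)$.
\begin{enumerate}
\item If $G$ is a group that does not contain $\Z^q$, then every continuous map $\Xan \to BG$ is zero on $\HH_q$.
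\item If $\Xan$ is aspherical and $h^{0,q}(\Xan) \neq 0$, then $\Gamma$ contains $\Z^q$.
\item If $\Gamma' \subset \Gamma$ has finite index, then $\HH_2(\Gamma',\Q)$ is spanned by the classes of subgroups isomorphic to $\Z^2$.
\end{enumerate}
\end{satz}

\begin{proof}
Statement (1) follows from Corollary \ref{kor main} and Lemma \ref{lem groups}, and (2) is the case $G = \Gamma$.

For (3), the covering space of $\Xan$ that corresponds to $\Gamma'$ is a connected analytic space, finite and \'etale over $\Xan$. By GAGA it is the analytification of a smooth proper variety $X'$. The map $\HH_2({X'}^{\an}) \to \HH_2(B\Gamma')$ is surjective by Hopf's theorem. We now apply Corollary \ref{kor main} to $X'$, and then Lemma \ref{lem groups}.
\end{proof}

\subsection{Comparison with the tropical Hodge index condition}

We recall Cartwright's definition \cite[Definition 2.1]{CartSurf}, in the case where the links have no loops.
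A \emph{tropical surface} is a finite connected two-dimensional $\Delta$-complex with an integer $\alpha(v,e)$ for every endpoint $v$ of every edge $e$, subject to two conditions.
First, if $e$ has endpoints $v$ and $w$, then $\alpha(v,e) + \alpha(w,e)$ is the number of triangles containing $e$.
Second, for every vertex $v$ the following matrix $M_v$ has exactly one positive eigenvalue. It is obtained from the adjacency matrix of the link of $v$ by putting $-\alpha(w,e)$ on the diagonal at the edge $e = vw$.
For a degeneration of surfaces, these conditions express the triple point formula and the Hodge index theorem. They do not imply toral homology.

\begin{prop} \label{prop example}
There is a tropical surface $\Sigma$ with $\HH_2(\Sigma) \neq 0$ that has no non-zero toral class in degree $2$. In particular, for $X$ as in Corollary \ref{kor main}, every continuous map $\Xan \to \Sigma$ is zero on $\HH_2$.
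\end{prop}

\begin{proof}
We use a coset complex of a triangle of unipotent groups, a construction that is familiar from the study of Kac--Moody--Steinberg groups (cf.~\cite{EJ, CCKW}).

Let $U$ be the unipotent radical of a Borel subgroup of $\mathrm{Sp}_4(\F_{16})$, and let $a, b \colon \F_{16} \to U$ parametrize the two simple root groups.
Let $\Lambda$ be the graph with edge set $U$ and vertex set $U/\im a \sqcup U/\im b$. It is $16$-regular.
The spherical building of $\mathrm{Sp}_4(\F_{16})$ is the incidence graph of a generalized quadrangle. It has girth $8$, and its eigenvalues are $\pm 17$, $\pm\sqrt{32}$ and $0$.
The graph $\Lambda$ is the subgraph induced on the vertices that are opposite to a vertex of the chamber fixed by $U$. So $\Lambda$ has girth at least $8$, and by interlacing its second largest eigenvalue is at most $\sqrt{32} < 8$.

Dividing $U$ by the non-simple root groups gives homomorphisms $\varphi, \psi \colon U \to \F_{16}$ with $\varphi a = \psi b = \mathrm{id}$ and $\varphi b = \psi a = 0$.
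Let $Q_1, Q_2, Q_3 \subset U^3$ be the images of $(a,1,b)$, $(b,a,1)$ and $(1,b,a)$, and let $Q$ be the finite group that they generate.
The map $u \mapsto (u, a\psi(u), b\varphi(u))$ identifies $(U, \im a, \im b)$ with $(\langle Q_1,Q_2 \rangle, Q_1, Q_2)$. By cyclic symmetry the same holds for the other two pairs.

Let $\Sigma$ be the complex whose triangles are the elements of $Q$, whose edges are the cosets of the groups $Q_i$, and whose vertices are the cosets of the groups $\langle Q_i, Q_j \rangle$ for $i < j$. It is connected, each edge lies in $16$ triangles, and each link is isomorphic to $\Lambda$. We put $\alpha(v,e) := 8$ for all $v$ and $e$. Then $M_v$ is the adjacency matrix of $\Lambda$ minus $8$ times the identity, and it has exactly one positive eigenvalue. So $\Sigma$ is a tropical surface.

We have $\chi(\Sigma) = |Q| \, (1 - 3/16 + 3/16^4) > 1$, and hence $\HH_2(\Sigma) \neq 0$.
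Give each triangle the metric of the hyperbolic triangle with all angles $\pi/4$. Since $\Lambda$ has girth at least $8$, the link condition \cite[Chapter II.5]{BH} shows that $\Sigma$ is locally $\mathrm{CAT}(-1)$. Thus $\Sigma$ is aspherical with hyperbolic fundamental group. This group does not contain $\Z^2$, so the first claim follows from Lemma \ref{lem groups}. The second then follows from Corollary \ref{kor main}.
\end{proof}

\end{document}
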